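\documentclass[reqno,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\E}{\mathrm{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\esper}{\mathbb{E}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\unit}{\mathrm{U}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\hendo}{\mathrm{End}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leb}{\mathscr{L}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
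\newtheorem*{example}{Example}

\title[The cut-off time on curved and homogeneous spaces]{The cut-off time of Brownian motions\\ on curved and homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Total variation distances are usually bounded from above by $\leb^2$-norms. We prove that for diffusions with non-negative curvature this step can be reversed, with constants that do not depend on the dimension. Let $\tau$ be the time at which the return density $p_{2t}(x,x)$ is equal to $2$.
\begin{enumerate}
\item If the curvature is at least $\kappa>0$, the total variation mixing time is $\tau+O(1/\kappa)$.
\item If the curvature is non-negative, a cut-off can only occur between $\tau/2$ and $\tau$, and both ends are attained. On homogeneous manifolds, the spectrum alone decides whether there is a cut-off.
\item For every proper closed subgroup $H$ of a classical simple compact group $G$ of $N\times N$ matrices, the Brownian motion on $G/H$ has a cut-off at time $\log (NA_H)+O(1)$, where $A_H$ is the sub-exponential norm of the trace on $H$.
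\end{enumerate}
The theorem of Salez gives the existence of such cut-offs but not their position, and the last item contains the cut-off times found by M\'eliot for symmetric spaces. The main tool is a monotonicity formula for R\'enyi divergences, dual to the local hypercontractivity of Bakry, Bolley and Gentil.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The upper bound lemma for random permutations}
Shuffle $n$ cards by repeatedly exchanging two cards chosen at random. Diaconis and Shahshahani \cite{DS81} showed that the deck passes abruptly from order to disorder after about $\frac12 n\log n$ exchanges. Their proof has two halves, and it is the model for a large part of the literature on the \emph{cut-off phenomenon}.
\begin{enumerate}
\item If $\mu$ has density $p$ with respect to the equilibrium $\pi$, then
\begin{equation}\label{ubl}
\dtv(\mu,\pi)=\frac12\,\|p-1\|_{\leb^1(\pi)}\le \frac12\,\|p-1\|_{\leb^2(\pi)} .
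\end{equation}
This is the \emph{upper bound lemma}. Its right-hand side can be computed by harmonic analysis.
\item One exhibits an event, here the presence of many fixed points, which separates $\mu$ from $\pi$ until the time found in the first half.
\end{enumerate}
Nothing forces the two halves to meet. On lamplighter groups the mixing times in $\leb^1$ and in $\leb^2$ can have different orders of magnitude \cite{PR04}, and on $\SO(n)$ there are conjugacy-invariant walks with cut-offs at two different times for the two norms \cite{HJ17}. So the second half has had to be done again for each model.

We shall prove that for Brownian motions on curved spaces the second half is automatic. The upper bound lemma gives the right time in positive curvature, and it is wrong by a factor of at most $2$ in non-negative curvature.

\subsection{Curved manifolds and homogeneous spaces}\label{setting}
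Let $M$ be a complete connected Riemannian manifold of positive dimension, possibly with a convex boundary, and let $\pi=\E^{-U}\mathrm{vol}$ be a probability measure on $M$ with $U$ smooth. The Brownian motion $(X_t)_{t\ge0}$ on $(M,\pi)$ is the diffusion with generator $L=\frac12(\Delta-\nabla U\cdot\nabla)$, reflected on the boundary. We say that the \emph{curvature is at least} $\kappa\in\R$ if
$$\Ric+\mathrm{Hess}\,U\ge\kappa .$$
For $\kappa=0$ this covers closed manifolds with non-negative Ricci curvature, convex bodies, and Langevin diffusions in convex potentials.

We write $P_t$ for the semigroup, $p_t(x,y)$ for its density with respect to $\pi$, and $\gamma$ for the spectral gap of $-L$. We assume that $\gamma>0$. This holds if $M$ is compact, and one always has $\gamma\ge\kappa/2$ when $\kappa>0$ \cite{BGL14}. Fix a starting point $x$, denote $\mu_t$ the law of $X_t$, and set
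$$d(t)=\dtv(\mu_t,\pi),\qquad \tmix(\eps)=\inf\{t\,:\,d(t)\le\eps\}.$$
A sequence of such processes has a \emph{cut-off} if $\tmix(\eps)/\tmix(1-\eps)\to1$ for every $\eps\in(0,1)$. When the distances are maximized over $x$ and measured in $\leb^p$, one speaks of a \emph{max-$\leb^p$-cut-off}.

The square of the norm in \eqref{ubl} is
\begin{equation}\label{chi}
Z(t)=\|p_t(x,\cdot)-1\|^2_{\leb^2(\pi)}=p_{2t}(x,x)-1,\qquad\text{and}\qquad Z(t+s)\le \E^{-2\gamma s}Z(t).
\end{equation}
It decreases continuously from $+\infty$ to $0$. The \emph{spectral time} $\tau=\tau(x)$ is the solution of $Z(\tau)=1$.

Suppose that $M$ is compact and \emph{homogeneous}, that is, $U$ is constant and the isometry group is transitive. Let $\gamma=\gamma_1\le\gamma_2\le\cdots$ be the non-zero eigenvalues of $-L$, repeated according to multiplicity. The return density is then independent of $x$, so
\begin{equation}\label{heattrace}
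Z(t)=\sum_{k\ge1}\E^{-2\gamma_kt},
\end{equation}
and $\tau$ depends only on the spectrum.

Our main examples are the quotients $G/H$, where $G$ is a classical group $\SO(N)$, $\SU(N)$ or $\USp(N/2)$, acting on $V=\C^N$, and $H$ is a proper closed subgroup. As in \cite{Mel14}, the metric on $G$ is $-N\,\tr(XY)$ for $\SU(N)$ and $-\frac N2\,\tr(XY)$ in the two other cases, with traces taken in $V$. The quotient carries the induced metric.

\subsection{The results of Chen--Saloff-Coste, M\'eliot and Salez}
For $p>1$ the theory is complete. Chen and Saloff-Coste \cite{CSC08} proved that a max-$\leb^p$-cut-off occurs for one $p\in(1,\infty]$ if and only if it occurs for all of them, and if and only if $\gamma\max_x\tau(x)\to\infty$.

In total variation, cut-off times were first obtained space by space. Saloff-Coste treated the spheres \cite{SC94} and bounded the mixing times of simple compact groups \cite{SC04}. M\'eliot \cite{Mel14} found the cut-off time $2\log N$ for the three families of classical groups, and $\log N$ for the seven other classical families of symmetric spaces. His lower bounds come from the variance of a zonal spherical function, computed in each family. A general theorem came later.

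\begin{theorem}[Salez \cite{Sal25}]\label{salez}
If the curvature is non-negative and $\eps\in(0,\frac12)$, then
$$\tmix(\eps)-\tmix(1-\eps)\le C_\eps\left(\frac1\gamma+\sqrt{\frac{\tmix(1-\eps)}{\gamma}}\right),$$
where $C_\eps$ depends only on $\eps$. In particular, Peres' condition $\gamma\,\tmix(1-\eps)\to\infty$, for all such $\eps$, implies a cut-off.
\end{theorem}

When $\kappa>0$ the window is $O(1/\kappa)$ \cite{Sal25}. Pedrotti and Salez \cite{PS26} recently extended this bound to general Markov processes, replacing $\kappa$ by a Poincar\'e constant of the laws $\mu_t$. These results control the width of the transition and not its position. Moreover, the hypothesis of Theorem \ref{salez} involves the total variation mixing time, which is the unknown quantity. Chafa\"i and Fathi \cite{CF24} identified the position for diffusions whose spectral gap is equal to the lower bound given by the curvature. We know of no earlier general result without this rigidity.

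\subsection{Statement of the main results}
\begin{theorem}\label{main}
Suppose that the curvature is at least $\kappa\ge0$. For every starting point and every $\eps\in(0,1)$,
\begin{equation}\label{mainflat}
\frac\tau2-\sqrt{\frac{\tau}{2\gamma}\log\frac1{1-\eps}}\;\le\;\tmix(\eps)\;\le\;\tau+\frac1\gamma\log\frac1\eps .
\end{equation}
If $\kappa>0$, then moreover
\begin{equation}\label{mainpos}
\tmix(\eps)\;\ge\;\tau-\frac{\log4}{\kappa}-\frac1\gamma\log\frac1{1-\eps}.
\end{equation}
The constant $\frac12$ in \eqref{mainflat} cannot be improved.
\end{theorem}

The upper bound is just \eqref{ubl}; the content of the theorem is in the two lower bounds. They show that any sequence with $\kappa\tau\to\infty$ has a total variation cut-off \emph{at time $\tau$}. For instance, every quotient of a compact semisimple group, with the metric given by the Killing form, has curvature at least $\frac14$. Its mixing time is thus determined by its spectrum up to an additive constant that depends only on $\eps$.

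\begin{corollary}\label{criterion}
Consider a sequence of compact manifolds with non-negative curvature.
\begin{enumerate}
\item It has a max-$\leb^1$-cut-off if and only if it has a max-$\leb^p$-cut-off for some, and then for all, $p\in(1,\infty]$.
\item If the manifolds are homogeneous, there is a cut-off in total variation if and only if
\begin{equation}\label{multiplicity}
\sup_{k\ge1}\ \frac{\gamma_1}{\gamma_k}\,\log k\;\longrightarrow\;+\infty .
\end{equation}
\end{enumerate}
\end{corollary}

Diaconis \cite{Dia96} suggested that cut-offs are caused by a high multiplicity at the bottom of the spectrum. Condition \eqref{multiplicity} turns this explanation into a necessary and sufficient criterion for these spaces.

For the classical groups, $\tau$ can be computed for all subgroups at once. Set
$$A_H=\sup_{j\ge1}\ \frac1j\left(\int_H|\tr\,h|^j\,dh\right)^{1/j},$$
where $j$ runs over the integers and $dh$ is the Haar probability measure of $H$. One has $\frac12\le A_H\le N$, the lower bound coming from $\int_H|\tr\, h|^2\,dh=\dim\hendo_H(V)\ge1$.

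\begin{theorem}\label{classical}
There are absolute constants $N_0$ and $C$ with the following property. For $N\ge N_0$, for every classical group $G$ and every proper closed subgroup $H$, the Brownian motion on $G/H$ satisfies
$$\big|\tmix(\eps)-\log(NA_H)\big|\le C+6\log\frac1{\min(\eps,1-\eps)}\qquad\text{for all }\eps\in(0,1).$$
\end{theorem}

Here are some values, up to a bounded factor for $A_H$ and a bounded additive term for the time. They are checked in the appendix.
$$
\renewcommand{\arraystretch}{1.35}
\begin{array}{|c|c|c|}
\hline G/H& A_H&\text{cut-off time}\\ \hline\hline
\text{the group }G&N&2\log N\\ \hline
\text{Grassmannians and spaces of structures}&1&\log N\\ \hline\hline
\text{Stiefel manifolds }\SO(N)/\SO(N-k)&k&\log N+\log k\\ \hline
\text{flag manifolds }\SU(N)/\mathrm S(\unit(n_1)\times\cdots\times\unit(n_r))&\sqrt r&\log N+\frac12\log r\\ \hline
\SU(a^m)/\SU(a)^{\otimes m},\ m\ge2\text{ fixed}&a^{m-2}&(2-\frac2m)\log N\\ \hline
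\end{array}
$$
The first two lines are the cut-off times of \cite{Mel14}. In the last line with $m\ge3$, the cut-off time is not visible in any bounded range of eigenvalues.

The lower bounds come from one inequality. For $q>0$, the \emph{R\'enyi divergence} of order $q$ of $\mu_t$ is
$$D_q(t)=\frac1{q-1}\log\int_Mp_t(x,y)^q\,\pi(dy),$$
and $D_1(t)$ is the relative entropy. Put $\omega(t)=(\E^{\kappa t}-1)/\kappa$, with $\omega(t)=t$ if $\kappa=0$.

\begin{theorem}\label{monotone}
Suppose that the curvature is at least $\kappa\in\R$. For every $c>0$, the function $t\mapsto D_{c\,\omega(t)}(t)$ is non-increasing on $(0,+\infty)$. In particular, in non-negative curvature, $q\mapsto D_q(qt)$ is non-increasing.
\end{theorem}

We obtain this by duality from the local reverse hypercontractivity of Bakry, Bolley and Gentil \cite{BBG12}, whose short proof we recall. The usual hypercontractivity, relative to $\pi$, also raises the order of a R\'enyi divergence along a diffusion (see \cite{VW19}). But it multiplies $q-1$ by a constant, so it never crosses $q=1$. In Theorem \ref{monotone} it is $q$ that gets multiplied. One can therefore go from the orders $q<1$, which total variation controls, to the order $q=2$, which is spectral. The idea of using a functional inequality for $\mu_t$ rather than for $\pi$ is the one of \cite{Sal25,PS26}. For flat tori, $\tau$ is essentially the square of the smoothing parameter of a lattice, and related comparisons up to constant factors appear in \cite{CDLP13}.

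\subsection{Organization of the paper}
Section \ref{renyi} proves Theorem \ref{monotone} and deduces a converse to the upper bound lemma. Section \ref{location} proves Theorem \ref{main} and Corollary \ref{criterion}. The rest of the paper proves Theorem \ref{classical}. Section \ref{fourier} expresses $Z(t)$ as a sum over representations, and Sections \ref{upper} and \ref{lower} bound this sum from above and from below.

\section{R\'enyi divergences of the densities}\label{renyi}

\subsection{A variational formula}
For a positive function $g$ and a probability measure $\mu$, write $\|g\|_{r,\mu}=\mu(g^r)^{1/r}$ if $r\neq0$, and $\|g\|_{0,\mu}=\exp\mu(\log g)$. Call \emph{test function} a smooth positive function on $M$ which is constant outside a compact subset of the interior. The following formula is known \cite{ACD15}.

\begin{lemma}\label{variational}
Let $q>0$ and $r=1-\frac1q$. Then
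$$D_q(t)=\sup_g\ \log\frac{\|g\|_{r,\mu_t}}{\pi(g)},$$
where the supremum may be taken over the measurable functions bounded away from $0$ and $\infty$, or over the test functions.
\end{lemma}

\begin{proof}
Write $p=p_t(x,\cdot)$. For $q=1$ this is the Donsker--Varadhan formula. For $q>1$, H\"older's inequality gives $\pi(pg^r)\le\pi(p^q)^{1/q}\,\pi(g)^r$. For $q<1$, it gives
$$\pi(p^q)=\pi\big((pg^r)^q\,g^{1-q}\big)\le\pi(pg^r)^q\,\pi(g)^{1-q}.$$
In both cases, this means that $\|g\|_{r,\mu_t}\le\E^{D_q(t)}\pi(g)$.

For the converse, suppose first that $q>1$, and take $g=\min(p,n)^q$. Then $\pi(pg^r)\ge\pi(g)$, so the logarithm of the ratio is at least $\frac1{q-1}\log\pi(g)$, and this tends to $D_q(t)$ as $n\to\infty$. One bounds $g$ away from $0$ by a further truncation. If $q<1$, take $g=\max(\frac1n,\min(p,n))^q$. Both $g$ and $pg^r$ converge to $p^q$ and are at most $1+p$, so dominated convergence applies. Finally, a measurable function with values in $[a,b]\subset(0,\infty)$ is an almost everywhere limit of test functions with values in $[a,b]$.
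\end{proof}

\subsection{Local hypercontractivity}
The curvature enters through the following classical facts; see \cite[Chapters 3 and 5]{BGL14}, and \cite[Chapters 2 and 3]{Wan14} for manifolds with or without boundary. If the curvature is at least $\kappa$, the diffusion does not explode. For $f$ smooth, bounded and with bounded gradient, one has $|\nabla P_tf|\le\E^{-\kappa t/2}P_t|\nabla f|$, and the \emph{local logarithmic Sobolev inequality}
\begin{equation}\label{lsi}
\Ent_{\mu_t}(f^2)\le2\,\frac{\omega(t)}{\omega'(t)}\;\mu_t\big(|\nabla f|^2\big).
\end{equation}
Here $\Ent_\mu(F)=\mu(F\log F)-\mu(F)\log\mu(F)$, and $\omega/\omega'=(1-\E^{-\kappa t})/\kappa$.

\begin{proposition}[see \cite{BBG12}]\label{hyper}
Let $c>0$ and $r(s)=1-\frac1{c\,\omega(s)}$. For $0<t_1<t_2$ and every test function $g$,
$$\|g\|_{r(t_2),\,\mu_{t_2}}\le\|P_{t_2-t_1}g\|_{r(t_1),\,\mu_{t_1}} .$$
\end{proposition}

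\begin{proof}
Let $u_s=P_{t_2-s}\,g$ for $s\le t_2$. These functions are bounded away from $0$ and $\infty$, they have uniformly bounded gradients, and they satisfy the Neumann condition. Hence $Y_s=u_s(X_s)$ is a bounded martingale with bracket $|\nabla u_s|^2(X_s)\,ds$. For $r\ne0$ set
$$\Phi(s,r)=\frac1r\log\esper[Y_s^r],\qquad I(s,r)=\frac{\esper\big[Y_s^{r-2}\,|\nabla u_s|^2(X_s)\big]}{\esper[Y_s^r]} .$$
It\^o's formula gives $\partial_s\Phi=\frac{r-1}2\,I$. Inequality \eqref{lsi} for $f=u_s^{r/2}$ gives
$$\partial_r\Phi=\frac{\Ent_{\mu_s}(u_s^r)}{r^2\,\mu_s(u_s^r)}\le\frac{\omega(s)}{2\,\omega'(s)}\,I .$$
Since $r'(s)=(1-r(s))\,\omega'(s)/\omega(s)$ is positive, we obtain
$$\frac d{ds}\,\Phi(s,r(s))\le\frac I2\left(r(s)-1+\frac{\omega(s)}{\omega'(s)}\,r'(s)\right)=0$$
whenever $r(s)\neq0$. There is at most one value of $s$ with $r(s)=0$, and $\Phi$ extends continuously to it by $\Phi(s,0)=\esper[\log Y_s]$. So $\Phi(t_2,r(t_2))\le\Phi(t_1,r(t_1))$.
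\end{proof}

\begin{proof}[Proof of Theorem \ref{monotone}]
Let $t_1<t_2$ and $q_i=c\,\omega(t_i)$, so that $r(t_i)=1-1/q_i$. Let $g$ be a test function. Proposition \ref{hyper}, Lemma \ref{variational} and the invariance of $\pi$ give
$$\|g\|_{r(t_2),\,\mu_{t_2}}\le\|P_{t_2-t_1}g\|_{r(t_1),\,\mu_{t_1}}\le\E^{D_{q_1}(t_1)}\,\pi(P_{t_2-t_1}g)=\E^{D_{q_1}(t_1)}\,\pi(g).$$
Taking the supremum over $g$ yields $D_{q_2}(t_2)\le D_{q_1}(t_1)$.
\end{proof}

\subsection{The lower bound lemma}
\begin{proposition}\label{lbl}
Let $\theta>q\ge1$, and let $t,t'>0$ satisfy $\omega(t')=\theta\,\omega(t)$. Then
\begin{equation}\label{renyitv}
D_q(t')\le\frac\theta{\theta-q}\,\log\frac1{1-d(t)} .
\end{equation}
In particular, if $\theta>2$,
\begin{equation}\label{converse}
d(t)\ge1-\big(1+Z(t')\big)^{-(1-2/\theta)} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\alpha=q/\theta\in(0,1)$ and $p=p_t(x,\cdot)$. Since $p^\alpha\ge\min(p,1)$, we have $\pi(p^\alpha)\ge1-d(t)$. Thus $D_\alpha(t)\le\frac1{1-\alpha}\log\frac1{1-d(t)}$. By Theorem \ref{monotone}, $D_q(t')\le D_\alpha(t)$. This is \eqref{renyitv}, and \eqref{converse} follows because $D_2(t')=\log(1+Z(t'))$.
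\end{proof}

\section{The cut-off time in non-negative curvature}\label{location}

\subsection{Proof of the inequalities of Theorem \ref{main}}
By \eqref{chi}, for $s\ge0$,
\begin{equation}\label{twosides}
Z(\tau+s)\le\E^{-2\gamma s},\qquad\text{and}\qquad Z(t')\ge\E^{2\gamma s}\ \text{ if }0<t'\le\tau-s .
\end{equation}
The first inequality and \eqref{ubl} give the upper bound in \eqref{mainflat}. For the lower bounds, set $\ell=\log\frac1{1-\eps}$. As $d$ is non-increasing, it suffices to prove that $d(t)>\eps$ at a suitable time $t$. We may assume that this time is positive, since otherwise there is nothing to prove.

Suppose that $\kappa>0$, and let $s=\ell/\gamma$ and $t=\tau-s-\frac{\log4}\kappa$. Since $\omega(t+u)\ge\E^{\kappa u}\omega(t)$ for $u\geq 0$, the solution of $\omega(t')=4\,\omega(t)$ satisfies $t'\le\tau-s$. Then \eqref{converse} with $\theta=4$ and \eqref{twosides} give $d(t)>1-\E^{-\gamma s}=\eps$. This proves \eqref{mainpos}.

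In general we use only that the curvature is at least $0$, so that $\omega(t)=t$. For $\delta>0$ let
$$\theta=2(1+\delta),\qquad s=\frac{(1+\delta)\,\ell}{2\gamma\delta},\qquad t=\frac{\tau-s}\theta .$$
Then $t'=\tau-s$ and $2\gamma s\,(1-2/\theta)=\ell$, so $d(t)>1-\E^{-\ell}=\eps$. Therefore
$$\tmix(\eps)\ge\frac\tau{2(1+\delta)}-\frac\ell{4\gamma\delta}\ge\frac\tau2-\frac{\delta\tau}2-\frac\ell{4\gamma\delta}.$$
The choice $\delta=\sqrt{\ell/(2\gamma\tau)}$ gives \eqref{mainflat}.\qed

\subsection{Optimality of the factor $\frac12$}
Take $M=[0,R]$, with $\pi$ proportional to $\E^{-y}dy$ and $x=R$. The curvature is $0$, and $X_t$ is a reflected Brownian motion with drift $-\frac12$.

Two copies of the process driven by the same noise stay ordered. So they have met when the upper one reaches $0$. From $R$, this happens no later than for the unreflected motion, hence before time $(2+o(1))R$ with probability tending to $1$ as $R\to\infty$. Therefore $\tmix(\eps)\le(2+o(1))R$.

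The non-constant Neumann eigenfunctions are
$$\varphi_k(y)=\E^{y/2}\Big(\cos w_ky-\frac{\sin w_ky}{2w_k}\Big),\qquad k\ge1,$$
where $w_kR$ is the $k$-th positive zero of the sine function. The eigenvalues are $\gamma_k=\frac18+\frac12w_k^2$. One has $\varphi_1(R)^2=\E^R$, and the square of the norm of $\varphi_1$ is $\frac R2(1+\frac1{4w_1^2})/(1-\E^{-R})\le R^3$ for $R\ge1$. Keeping only this term in the spectral expansion, $Z(t)\ge R^{-3}\E^{R-2\gamma_1t}$. Hence $\tau\ge(4-o(1))R$. As $\gamma\tau\to\infty$, \eqref{mainflat} shows that $\tmix(\eps)/\tau\to\frac12$. This ends the proof of Theorem \ref{main}.\qed

\subsection{Proof of Corollary \ref{criterion}}
We need Theorem \ref{salez}. It can be deduced from \eqref{renyitv}, and we give the argument so as to cover manifolds with boundary.

Let $t=\tmix(1-\eps)$ and $t'=(1+\delta)t$. By \eqref{renyitv}, $D_1(t')\le K=(1+\frac1\delta)\log\frac1\eps$. Write $p=p_{t'}(x,\cdot)$ and $a=2(K+1)/\eps$. Since $p\log p\ge-1$, we have $\mu_{t'}(p>\E^a)\le(K+1)/a=\eps/2$. The function $p\,\mathbf 1_{p\le\E^a}$ has norm at most $\E^{a/2}$ in $\leb^2(\pi)$. Consequently
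$$d(t'+s)\le\frac\eps2+\frac12\,\E^{a/2-\gamma s}.$$
Thus $\tmix(\eps)-t\le\delta t+C_\eps(1+\frac1\delta)/\gamma$, and optimizing over $\delta$ gives Theorem \ref{salez}.

Now let $T=\max_x\tau(x)$ and $T_1(\eps)=\max_x\tmix(\eps)$. If $\gamma T\to\infty$, then \eqref{mainflat} shows that $\gamma T_1(\eps)\to\infty$ for every $\eps$, and Theorem \ref{salez} gives a max-$\leb^1$-cut-off.

Suppose instead that $\gamma T$ is bounded along a subsequence. Then so is $\gamma T_1(\frac14)$, by \eqref{mainflat}. Testing against a first eigenfunction, at a point where its modulus is maximal, gives $\max_xd(t)\ge\frac12\E^{-\gamma t}$. So $\gamma T_1(\eps)\ge\log\frac1{2\eps}$, which for small $\eps$ is at least $2\gamma T_1(\frac14)$ along the subsequence. There is no cut-off. Hence a max-$\leb^1$-cut-off is equivalent to $\gamma T\to\infty$, and the first item follows from the theorem of Chen and Saloff-Coste.

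In the homogeneous case $T=\tau$. Set $t_*=\sup_k\log(k+1)/(2\gamma_k)$. By \eqref{heattrace}, $Z(2t_*)\le\sum_{k\ge1}(k+1)^{-2}<1$, and $1=Z(\tau)\ge k\,\E^{-2\gamma_k\tau}$ for all $k$. Therefore
$$\sup_{k\ge1}\frac{\log k}{2\gamma_k}\le\tau\le2t_*\le\sup_{k\ge1}\frac{\log k}{\gamma_k}+\frac{\log2}{\gamma_1}.$$
So $\gamma\tau\to\infty$ if and only if \eqref{multiplicity} holds.\qed

\section{Fourier expansion of the return density}\label{fourier}

From now on $G$ is a classical group, $H$ is a proper closed subgroup, and $N$ is larger than an absolute constant. We write $A=A_H$.

\subsection{Reduction to the spectral time}
The Ricci tensor of $G$ is $-\frac14$ times the Killing form. With our normalization it is the metric multiplied by $\frac{N-2}{2N}$, $\frac12$ or $\frac{N+2}{2N}$, for $\SO(N)$, $\SU(N)$ and $\USp(N/2)$ respectively. The map $G\to G/H$ is a Riemannian submersion with totally geodesic fibers, so the Ricci curvature of $G/H$ has the same lower bound \cite[Chapter 9]{Bes87}. We can thus take $\kappa=\frac13$, and $\gamma\ge\frac16$. By Theorem \ref{main}, Theorem \ref{classical} reduces to the estimate
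\begin{equation}\label{goal}
\tau=\log(NA)+O(1),
\end{equation}
with an absolute implied constant.

Let $V_\lambda$ run over the irreducible representations of $G$. Denote $d_\lambda$ the dimension, $\chi_\lambda$ the character, and $B(\lambda)$ the eigenvalue of $-\Delta$ on the matrix coefficients. By the Peter--Weyl theorem, $V_\lambda$ occurs $\dim V_\lambda^H$ times in $\leb^2(G/H)$. So \eqref{heattrace} reads
\begin{equation}\label{series}
Z(t)=\sum_{\lambda\ne0}d_\lambda\,\dim V_\lambda^H\;\E^{-tB(\lambda)} .
\end{equation}

\subsection{Labels, dimensions and eigenvalues}
We label $V_\lambda$ by a pair $(\lambda^+,\lambda^-)$ of partitions with at most $N/2$ rows each.
\begin{itemize}
\item For $\SO(N)$ and $\USp(N/2)$, $\lambda^+$ is the highest weight and $\lambda^-$ is empty. For $\SO(N)$, a partition with exactly $N/2$ rows labels two representations, which differ by the sign of the last coordinate.
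\item For $\SU(N)$, we shift the highest weight so that its coordinate of index $\lceil N/2\rceil$ is zero. Then $\lambda^+$ and $\lambda^-$ list its positive coordinates and the opposites of its negative coordinates.
\end{itemize}
The \emph{size} of the label is $|\lambda|=|\lambda^+|+|\lambda^-|$. A \emph{box} $(i,c)$ of $\lambda$ is a box of $\lambda^+$ or of $\lambda^-$, in row $i$ and column $c$. We write $\lambda!=|\lambda^+|!\,|\lambda^-|!$ and $f^\lambda=f^{\lambda^+}f^{\lambda^-}$, where $f^{\lambda^\pm}$ is the number of standard tableaux of shape $\lambda^\pm$. We refer to \cite{GW09} for the standard facts used in the next lemma.

\begin{lemma}\label{facts}
The following statements hold for the three families.
\begin{enumerate}
\item For $l\ge1$, at most $4^l$ irreducible representations have size $l$.
\item $\sum_{(i,c)\in\lambda}(N-2i+c)\le N\,B(\lambda)\le\sum_{(i,c)\in\lambda}(N+2c)$.
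\item $V_\lambda$ occurs at least $f^\lambda$ times in $V^{\otimes|\lambda^+|}\otimes(V^*)^{\otimes|\lambda^-|}$, and $d_\lambda\le\frac{f^\lambda}{\lambda!}\prod_{(i,c)\in\lambda}(N+c)$.
\item If $|\lambda|\le N/8$, then $d_\lambda\ge\frac{f^\lambda}{\lambda!}\,(N/4)^{|\lambda|}$.
\item If $j\le N/8$ is even, every constituent $V_\lambda$ of $(V\otimes V^*)^{\otimes j/2}$ has size at most $j$ and multiplicity at most $j^{\,j-|\lambda|}f^\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) An integer $l\ge1$ has at most $2^{l-1}$ partitions, and $(l+1)2^l\le4^l$.

(2) The Casimir eigenvalues are listed in \cite[\S2.3]{Mel14}. They can be written
$$N\,B(\lambda)=\sum_{\pm}\sum_i\lambda_i^\pm\,(\lambda_i^\pm+N-2i+e)-Q,$$
with $e=0,1,2$ for $\SO$, $\SU$, $\USp$. Here $Q=(|\lambda^+|-|\lambda^-|)^2/N$ for $\SU(N)$, and $Q=0$ otherwise. As there are at most $N/2$ rows in each partition, the Cauchy--Schwarz inequality gives $0\le Q\le\frac12\sum_{\pm,i}(\lambda_i^\pm)^2$. It remains to write $(\lambda_i^\pm)^2=\sum_{c\le\lambda_i^\pm}(2c-1)$.

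(3) $V_\lambda$ is contained in the product of Schur modules $S_{\lambda^+}(V)\otimes S_{\lambda^-}(V^*)$. The multiplicity then follows from Schur--Weyl duality. The bound on $d_\lambda$ follows from the hook-content formula $\dim S_\nu(\C^n)=\frac{f^\nu}{|\nu|!}\prod_{(i,c)\in\nu}(n+c-i)$.

(4) Let $m=\lfloor N/2\rfloor$. In $\SO(N)$ and $\USp(N/2)$, the highest weight vector generates a copy of $S_{\lambda^+}(\C^m)$ under the subgroup $\unit(m)$. For $\SU(N)$, we extend $V_\lambda$ to $\unit(N)$. The highest weight vector then generates $S_{\lambda^+}(\C^m)\otimes S_{\lambda^-}(\C^{N-m})^*$ under $\unit(m)\times\unit(N-m)$. In the hook-content formula each factor is at least $m-|\lambda|+1\ge N/4$.

(5) We use Weyl's decomposition into traceless tensors; see \cite[Chapter 10]{GW09}, and \cite{Koi89} for mixed tensors. A tensor of order $j$ is a sum of traceless tensors of orders $l=j-2r$, with the invariant of $V\otimes V^*$ inserted in $r$ disjoint pairs of slots. There are at most $j^{2r}$ choices for these pairs. For each choice, the traceless tensors form a direct sum of representations $V_\lambda$ of size $l$, with multiplicities $f^\lambda$.
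\end{proof}

\section{Upper bounds after the cut-off time}\label{upper}

\begin{proposition}\label{propupper}
One has $\tau\le\log(NA)+C_0$, with $C_0=7+\log32$.
\end{proposition}

\begin{proof}
Let $t=\log(NA)+C_0$. Since $\frac12\le A\le N$, we have $\log N\le t\le3\log N$. We shall prove that the term of index $\lambda$ in \eqref{series} is at most $8^{-|\lambda|}$. Then $Z(t)\le\sum_{l\ge1}4^l\,8^{-l}=1$ by Lemma \ref{facts}(1), and so $\tau\le t$.

Call a column of $\lambda^+$ or $\lambda^-$ \emph{tall} if it has more than $N/\log N$ boxes. Write the highest weight as a sum of two dominant weights $\mu+\nu$, where $\mu$ is made of the tall columns and $\nu$ of the others. If there is a sign, it is carried by $\mu$. Then $V_\lambda\subset V_\mu\otimes V_\nu$, hence
$$d_\lambda\le d_\mu d_\nu,\qquad\dim V_\lambda^H\le\int_H\chi_\mu\chi_\nu\,dh\le d_\mu\,\|\chi_\nu\|_{\leb^2(H)} .$$
A column of height $k\le N/2$ contributes at least $k(N-k)\ge kN/2$ to the lower bound in Lemma \ref{facts}(2). Moving the short columns to the left only decreases their contribution. So
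$$B(\lambda)\ge\frac{|\mu|}2+b(\nu),\qquad\text{where }b(\nu)=\frac1N\sum_{(i,c)\in\nu}(N-2i+c).$$
The term of index $\lambda$ is thus at most the product of $d_\mu^2\,\E^{-t|\mu|/2}$ and of $d_\nu\,\|\chi_\nu\|_{\leb^2(H)}\,\E^{-t\,b(\nu)}$. We bound these two factors separately.

\emph{The tall columns.} $V_\mu$ lies in a tensor product of exterior powers of $V$ and $V^*$, one for each column. For $k>N/\log N$ one has $\binom Nk\le(\E\log N)^k$. Therefore, for $N$ large,
$$d_\mu^2\,\E^{-t|\mu|/2}\le\left(\frac{(\E\log N)^2}{\sqrt N}\right)^{|\mu|}\le8^{-|\mu|}.$$

\emph{The short columns.} Let $l=|\nu|$, which we may assume positive. For a box $(i,c)$ of $\nu$ we have $(N+c)\,\E^{-tc/N}\le N$, because $t\ge1$. We also have $\E^{2ti/N}\le\E^6$. So Lemma \ref{facts}(3) gives
$$d_\nu\,\E^{-t\,b(\nu)}\le\frac{f^\nu}{\nu!}\,\big(\E^6N\E^{-t}\big)^l .$$
Let $W=V^{\otimes|\nu^+|}\otimes(V^*)^{\otimes|\nu^-|}$. It contains $f^\nu$ copies of $V_\nu$, and therefore
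$$(f^\nu)^2\,\|\chi_\nu\|_{\leb^2(H)}^2=(f^\nu)^2\dim\hendo_H(V_\nu)\le\dim\hendo_H(W)=\int_H|\tr\,h|^{2l}\,dh\le(2lA)^{2l}.$$
Finally $l^l/\nu!\le\E^l\,l!/\nu!\le(2\E)^l$. Altogether,
$$d_\nu\,\|\chi_\nu\|_{\leb^2(H)}\,\E^{-t\,b(\nu)}\le\big(4\E^7NA\,\E^{-t}\big)^l=8^{-l}.\qedhere$$
\end{proof}

\section{Lower bounds before the cut-off time}\label{lower}

Thanks to Theorem \ref{main}, we need no discriminating event. We use only that each term of \eqref{series} is at most $1$ at time $\tau$:
\begin{equation}\label{eachterm}
\dim V_\lambda^H\le\frac{\E^{\tau B(\lambda)}}{d_\lambda}\qquad\text{for every }\lambda .
\end{equation}
Recall also that $\tau\le3\log N$, by Proposition \ref{propupper}.

\subsection{Moments of the trace}
\begin{proposition}\label{proplower}
One has $A\le C_1\max(1,\E^\tau/N)$ for an absolute constant $C_1$.
\end{proposition}

\begin{proof}
Set $a=\max(1,\E^\tau/N)$, and $n_l=\sum_{|\lambda|=l}f^\lambda\dim V_\lambda^H$. We first bound $n_l$ for $1\le l\le N/8$, by distinguishing two kinds of labels.

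\emph{Labels whose rows all have length at most $N/\log N$.} By Lemma \ref{facts}(2), $B(\lambda)\le l\,(1+2/\log N)$, so $\E^{\tau B(\lambda)}\le(\E^6\E^\tau)^l$. By \eqref{eachterm} and Lemma \ref{facts}(4),
$$f^\lambda\dim V_\lambda^H\le\lambda!\,\big(4\E^6\E^\tau/N\big)^l\le(4\E^6\,la)^l .$$
These labels contribute at most $(16\E^6\,la)^l$ to $n_l$.

\emph{Labels with a longer row.} Here we use $\dim V_\lambda^H\le d_\lambda$. By Lemma \ref{facts}(3),
$$f^\lambda d_\lambda\le(2N)^l\;\frac{(f^{\lambda^+})^2}{|\lambda^+|!}\,\frac{(f^{\lambda^-})^2}{|\lambda^-|!}.$$
The last two factors are Plancherel measures. Under the Plancherel measure of order $l'\le l$, the length of the first row has the law of the longest increasing subsequence of a uniform permutation of $l'$ letters. With $b=\lceil N/\log N\rceil$, the probability that it is at least $b$ is therefore at most
$$\binom{l}{b}\frac1{b!}\le\left(\frac{\E^2l}{b^2}\right)^b\le N^{-b/2}\le\E^{-N/2},$$
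for $N$ large. There are $l+1$ ways to split $l$ between $\lambda^+$ and $\lambda^-$, and either partition may contain the long row. Since $(N/2l)^l\le\E^{N/2}$, these labels contribute at most
$$2(l+1)\,(2N)^l\,\E^{-N/2}\le2(l+1)\,(4l)^l\le(16\,l)^l .$$

So $n_l\le(C_2\,la)^l$ with $C_2=16(\E^6+1)$, and $n_0=1$. For even $j\le N/8$, Lemma \ref{facts}(5) now gives
$$\int_H|\tr\,h|^j\,dh=\dim\big((V\otimes V^*)^{\otimes j/2}\big)^H\le\sum_{l=0}^jj^{\,j-l}\,n_l\le(j+1)\,(C_2\,ja)^j .$$
Hence $\frac1j\|\tr\|_{\leb^j(H)}\le2C_2a$ for these values of $j$. For odd $j\le N/8-1$ we use $\|\tr\|_{\leb^j(H)}\le\|\tr\|_{\leb^{j+1}(H)}$ and lose a factor $2$. For $j>N/8-1$ we have $\frac1j\|\tr\|_{\leb^j(H)}\le N/j\le16$.
\end{proof}

\subsection{Invariants of small degree}
It remains to remove the maximum with $1$ in Proposition \ref{proplower}. We use the solution of Larsen's eighth moment conjecture.

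\begin{theorem}[Guralnick--Tiep \cite{GT05}]\label{larsen}
Let $V=\C^N$ with $N\ge7$, and let $\mathcal G$ be $\mathrm{GL}(V)$, $\mathrm O(V)$ or $\mathrm{Sp}(V)$. Let $\mathcal H$ be a Zariski closed subgroup of $\mathcal G$ whose identity component is reductive. If $\dim\hendo_{\mathcal H}(V^{\otimes4})=\dim\hendo_{\mathcal G}(V^{\otimes4})$, then $\mathcal H$ contains $[\mathcal G,\mathcal G]$.
\end{theorem}

\begin{proof}[End of the proof of Theorem \ref{classical}]
The complexification of $H$ is reductive. It does not contain the complexification of $G$, which is $[\mathcal G,\mathcal G]$. For $N$ large, $G$ and $\mathcal G$ have the same invariants in $(V\otimes V^*)^{\otimes4}$. By Theorem \ref{larsen}, $H$ has strictly more invariants in this space. So $V_\lambda^H\ne0$ for some label of size $l$ with $1\le l\le8$.

For this label, Lemma \ref{facts} gives $d_\lambda\ge(N/4)^l/8!$ and $B(\lambda)\le l\,(1+16/N)$. Since $16\tau/N\le1$, inequality \eqref{eachterm} yields
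$$\left(\frac{N\E^{-\tau}}{4\E}\right)^l\le8!\,.$$
Thus $\E^\tau/N$ is bounded below by a positive absolute constant. Proposition \ref{proplower} then gives $\tau\ge\log(NA)-O(1)$. Together with Proposition \ref{propupper}, this proves \eqref{goal}.
\end{proof}

\begin{remark}
Theorem \ref{larsen} depends on the classification of finite simple groups. It is needed only when $A\le C_1$, and only to produce an invariant of bounded degree. For the subgroups of our table such an invariant is evident.
\end{remark}

\section{Appendix (the examples)}

On $\unit(n)$ one has $\esper[|\tr|^{2k}]\le k!$, and on $\mathrm O(n)$ and $\USp(n)$ one has $\esper[\tr^{2k}]\le(2k-1)!!$. Indeed, these moments are dimensions of spaces of invariants, which are spanned by permutations and by pairings respectively. The modulus of the trace has the same law on $\SU(n)$ as on $\unit(n)$, and $\SO(n)$ has index $2$ in $\mathrm O(n)$. So on all these groups
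\begin{equation}\label{subgaussian}
\|\tr\|_{\leb^j}\le C\sqrt j,
\end{equation}
with $C$ absolute.

\emph{Groups and symmetric spaces.} If $H$ is trivial, then $A_H=N$. For the Grassmannians and the spaces of structures, $|\tr\,h|$ is bounded by the sum of two variables satisfying \eqref{subgaussian}. So $A_H$ is bounded.

\emph{Stiefel manifolds.} For $1\le k\le N-2$, the trace is $k$ plus a centered variable satisfying \eqref{subgaussian}. So $k\le A_H\le k+C$.

\emph{Flag manifolds.} Multiplying by a uniform scalar does not change $|\tr\,h|$, so we may replace $H$ by $\unit(n_1)\times\cdots\times\unit(n_r)$. The trace is then a sum of $r$ independent centered variables of variance $1$ satisfying \eqref{subgaussian}. Its norm in $\leb^2$ is $\sqrt r$, and its norm in $\leb^j$ is $O(\sqrt{jr})$. So $A_H$ is of order $\sqrt r$.

\emph{Tensor products.} Let $H$ be the image of $\SU(a)^m$ acting on $(\C^a)^{\otimes m}$, with $m\ge2$ fixed. The trace is a product of $m$ independent traces, so $\|\tr\|_{\leb^j(H)}\le\min(C\sqrt j,a)^m$. This gives $A_H=O(a^{m-2})$.

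Conversely, $\SU(a)$ can be covered by $\E^{O(a^2)}$ balls of radius $\frac12$ for the operator norm. By invariance of the Haar measure, $|\tr|\ge a/2$ with probability at least $\E^{-O(a^2)}$. Taking $j=a^2$ shows that $A_H$ is at least a constant times $a^{m-2}$.

In this example, every moment of the trace of fixed order stays bounded as $a\to\infty$. So the representations of bounded size contribute to \eqref{series} only until time $\log N+O(1)$. For $m\ge3$ the cut-off takes place later, at time $(2-\frac2m)\log N$, and it is caused by representations whose size tends to infinity.

\begin{thebibliography}{CDLP13}

\bibitem[ACD15]{ACD15}
R.~Atar, K.~Chowdhary and P.~Dupuis.
Robust bounds on risk-sensitive functionals via R\'enyi divergence.
\emph{SIAM/ASA J. Uncertain. Quantif.}, 3:18--33, 2015.

\bibitem[BBG12]{BBG12}
D.~Bakry, F.~Bolley and I.~Gentil.
Dimension dependent hypercontractivity for Gaussian kernels.
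\emph{Probab. Theory Related Fields}, 154:845--874, 2012.

\bibitem[BGL14]{BGL14}
D.~Bakry, I.~Gentil and M.~Ledoux.
\emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem[Bes87]{Bes87}
A.~L. Besse. \emph{Einstein Manifolds}. Springer, 1987.

\bibitem[CF24]{CF24}
D.~Chafa\"i and M.~Fathi.
On cutoff via rigidity for high dimensional curved diffusions.
\texttt{arXiv:2412.15969}, 2024.

\bibitem[CSC08]{CSC08}
G.-Y. Chen and L.~Saloff-Coste.
The cutoff phenomenon for ergodic Markov processes.
\emph{Electron. J. Probab.}, 13:26--78, 2008.

\bibitem[CDLP13]{CDLP13}
K.-M. Chung, D.~Dadush, F.-H. Liu and C.~Peikert.
On the lattice smoothing parameter problem.
In \emph{IEEE Conference on Computational Complexity}, 2013.

\bibitem[Dia96]{Dia96}
P.~Diaconis.
The cutoff phenomenon in finite Markov chains.
\emph{Proc. Nat. Acad. Sci. U.S.A.}, 93:1659--1664, 1996.

\bibitem[DS81]{DS81}
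P.~Diaconis and M.~Shahshahani.
Generating a random permutation with random transpositions.
\emph{Z. Wahrsch. Verw. Gebiete}, 57:159--179, 1981.

\bibitem[GW09]{GW09}
R.~Goodman and N.~R. Wallach.
\emph{Symmetry, Representations, and Invariants}. Springer, 2009.

\bibitem[GT05]{GT05}
R.~M. Guralnick and P.~H. Tiep.
Decompositions of small tensor powers and Larsen's conjecture.
\emph{Represent. Theory}, 9:138--208, 2005.

\bibitem[HJ17]{HJ17}
B.~Hough and Y.~Jiang.
Cut-off phenomenon in the uniform plane Kac walk.
\emph{Ann. Probab.}, 45:2248--2308, 2017.

\bibitem[Koi89]{Koi89}
K.~Koike.
On the decomposition of tensor products of the representations of the classical groups: by means of the universal characters.
\emph{Adv. Math.}, 74:57--86, 1989.

\bibitem[M\'el14]{Mel14}
P.-L. M\'eliot.
The cut-off phenomenon for Brownian motions on compact symmetric spaces.
\emph{Potential Anal.}, 40:427--509, 2014. Section numbers refer to \texttt{arXiv:1210.0480}.

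\bibitem[PS26]{PS26}
F.~Pedrotti and J.~Salez.
The local product condition implies cutoff.
\texttt{arXiv:2607.05345}, 2026.

\bibitem[PR04]{PR04}
Y.~Peres and D.~Revelle.
Mixing times for random walks on finite lamplighter groups.
\emph{Electron. J. Probab.}, 9:825--845, 2004.

\bibitem[Sal25]{Sal25}
J.~Salez.
Cutoff for non-negatively curved diffusions.
\emph{Invent. Math.}, 2025. \texttt{arXiv:2501.01304}.

\bibitem[SC94]{SC94}
L.~Saloff-Coste.
Precise estimates on the rate at which certain diffusions tend to equilibrium.
\emph{Math. Z.}, 217:641--677, 1994.

\bibitem[SC04]{SC04}
L.~Saloff-Coste.
On the convergence to equilibrium of Brownian motion on compact simple Lie groups.
\emph{J. Geom. Anal.}, 14:715--733, 2004.

\bibitem[VW19]{VW19}
S.~Vempala and A.~Wibisono.
Rapid convergence of the unadjusted Langevin algorithm: isoperimetry suffices.
In \emph{Advances in Neural Information Processing Systems}, 32, 2019.

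\bibitem[Wan14]{Wan14}
F.-Y. Wang.
\emph{Analysis for Diffusion Processes on Riemannian Manifolds}. World Scientific, 2014.

\end{thebibliography}

\end{document}
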